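\documentclass{amsart}
\usepackage{a4wide}
\usepackage{amssymb}

\newcommand\QQ{\mathbb{Q}}
\newcommand\PP{\mathbb{P}}
\renewcommand\AA{\mathbb{A}}
\newcommand\OO{\mathcal{O}}
\newcommand\kbar{{\overline{k}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{center}
{\large Density of rational points on sextic double covers}\\
\bigskip

\begin{minipage}{5in}
\it Let $X$ be a double cover of $\PP^n$, branched along a smooth sextic, over a field of characteristic zero. For $n\geq 5$ we prove that the rational points on $X$, and on all its quadratic twists, become Zariski dense over a single extension of degree at most $60480$. It follows that rational points are potentially dense on every smooth Fano variety of dimension $n\geq 5$ and index at least $n-2$ over a number field. For $n=3$ and $n=4$ we obtain potential density when the sextic contains a curve of genus at most one that avoids an explicit finite set.
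\end{minipage}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Rational points on a variety are \emph{potentially dense} if they are Zariski dense over some finite extension of the ground field. This is conjectured to hold for all Fano varieties. In dimension three, work of Harris and Tschinkel \cite{HT} and of Bogomolov and Tschinkel \cite{BT} leaves only one family.

\begin{theorem}\label{threefolds}
Let $X$ be a smooth Fano threefold over a number field that is not geometrically a double cover of $\PP^3$ branched along a sextic. Then rational points are potentially dense on $X$.
\end{theorem}

Where unirationality is not available, the proof uses a fibration in curves of genus one. Smooth sextic double solids admit no such fibration, even birationally; see the introduction of \cite{CP}. When the sextic has a double point, the lines through that point do provide one. Bogomolov and Tschinkel \cite{BT} used this for double planes, and Cheltsov and Park \cite[Theorem F]{CP} for nodal double solids. Recently Cheltsov and Tschinkel \cite{CT} found a family of smooth sextic double solids, of codimension three in moduli, on which rational points are potentially dense.

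Sextic double covers occur in the classification of Fano varieties of index $n-2$ in every dimension $n$. Conte, Marchisio, and Murre \cite{CMM} showed that the general one is unirational when $n$ is sufficiently large. We prove potential density for \emph{every} smooth sextic double cover of dimension $n\geq5$. For a general sextic, the cases $n=3$ and $n=4$ remain open.

The section of the sextic by a tangent hyperplane is singular, so the construction of \cite{BT,CP} applies to it. As the point of tangency moves along a line in the sextic, these hyperplanes sweep out $\PP^n$, and we obtain an elliptic fibration that dominates the double cover. The two branches above the point of tangency give a point on the generic fiber. To see that it has infinite order, we make the branches collide; this use of ramified multisections goes back to \cite{BT,HT}. What has to be shown is that such a collision occurs without any generality assumption on the sextic. We deduce this from the residue theorem.

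\section{Setting and main theorems}\label{setting}

Let $k$ be a field of characteristic zero with algebraic closure $\kbar$. Fix an integer $n\geq 3$ and a form $f\in k[x_0,\ldots,x_n]$ of degree $6$ that defines a smooth hypersurface $S\subset\PP^n$. For a nonzero element $c$ of $k$, or of an extension of $k$, let
$$
X_c\colon\quad w^2=c\,f(x_0,\ldots,x_n)
$$
be the corresponding hypersurface in $\PP(1,\ldots,1,3)$, and put $X=X_1$. These are smooth Fano varieties of dimension $n$ and index $n-2$. Here the index is the largest integer dividing the canonical class in the geometric Picard group.

\begin{theorem}\label{mainone}
Suppose $n\geq 5$. There is an extension $k'$ of $k$ of degree at most $60480$ such that for every field extension $L$ of $k'$ and every $c\in L^*$, the set $X_c(L)$ is Zariski dense in $X_c$.
\end{theorem}

Combined with the classification of Fano varieties of large index and with known methods for the other families, this gives the following.

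\begin{corollary}\label{fano}
Rational points are potentially dense on every smooth Fano variety of dimension $n\geq 5$ and index at least $n-2$ over a number field.
\end{corollary}

The assumption $n\geq5$ serves only to produce a suitable line on $S$. To state what holds in every dimension, we need one definition.

\begin{definition}\label{planar}
A point $P\in S(\kbar)$ is planar if the intersection of $S$ with its tangent hyperplane at $P$ has multiplicity at least $3$ at $P$.
\end{definition}

By Lemma \ref{gauss} below there are only finitely many planar points.

\begin{theorem}\label{maintwo}
For every $n\geq 3$ the following statements hold.
\begin{enumerate}
\item If $S$ contains a line defined over $k$ with at most one planar point, then $X_c(k)$ is Zariski dense in $X_c$ for every $c\in k^*$.
\item If $S_\kbar$ contains an integral curve of geometric genus at most $1$ without planar points, then rational points are potentially dense on $X$.
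\end{enumerate}
\end{theorem}

\begin{remark}
Containing a line is a condition of codimension three on sextic surfaces, and for a general such surface we claim no priority over \cite{CT}. Theorem \ref{maintwo} cannot reach all sextic double solids, because a very general sextic surface contains no curve of genus at most $1$ \cite{Xu}. Similarly, a very general sextic threefold contains no rational curve \cite{Voisin}.
\end{remark}

Both theorems follow from Proposition \ref{explicit}, whose hypotheses can be checked directly on a given curve.

\section{Explicit fibrations}

We begin with the standard way of producing points from a section of infinite order. All varieties are integral.

\begin{lemma}\label{multiples}
Let $U$ be a variety over $k$ with $U(k)$ dense, and let $E$ be an elliptic curve over $F=k(U)$ with an $F$-point of infinite order. If the function field of a variety $Y$ over $k$ embeds over $k$ into $F(E)$, then $Y(k)$ is dense in $Y$.
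\end{lemma}
\begin{proof}
After shrinking $U$, the curve $E$ extends to an elliptic scheme $\mathcal{E}\to U$ and the point extends to a section. Its multiples are infinitely many distinct prime divisors on $\mathcal{E}$, each isomorphic to $U$. They all lie in the closure of $\mathcal{E}(k)$, so $\mathcal{E}(k)$ is dense. By assumption there is a dominant rational map from $\mathcal{E}$ to $Y$.
\end{proof}

\begin{lemma}\label{quartic}
Let $F$ be a field with a discrete valuation of residue characteristic zero. Let $a_0+a_1t+\cdots+a_4t^4$ be a separable polynomial of degree $4$ with coefficients in the valuation ring. Suppose that $a_1$ is a unit, and that $a_0=z^2$ for some $z\in F^*$ of positive valuation. Then the curve $y^2=a_0+a_1t+\cdots+a_4t^4$ is birational over $F$ to an elliptic curve with an $F$-point of infinite order.
\end{lemma}
\begin{proof}
Put $x=(2a_0+a_1t-2zy)/t^2$. This function is regular at the point $P=(0,z)$ and has a pole at $(0,-z)$. Eliminating $y$ gives
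\begin{equation}\label{quadratic}
(x^2-4a_0a_4)\,t^2-2(a_1x+2a_0a_3)\,t+a_1^2-4a_0a_2-4a_0x=0.
\end{equation}
With $\eta=\big((x^2-4a_0a_4)t-a_1x-2a_0a_3\big)/(2z)$ we therefore have $F(x,\eta)=F(t,y)$ and
$$
\eta^2=x^3+a_2x^2+(a_1a_3-4a_0a_4)x+(a_0a_3^2+a_1^2a_4-4a_0a_2a_4).
$$
This Weierstrass equation has integral coefficients, and it is nonsingular because the curve has genus $1$. Setting $t=0$ in \eqref{quadratic} yields $x(P)=a_1^2/(4a_0)-a_2$, which has negative valuation. The $x$-coordinate of $P$ on a minimal equation over the completion of $F$ then also has negative valuation \cite[Proposition VII.1.3]{Silverman}. Hence $P$ is a nonzero point in the kernel of reduction. In residue characteristic zero this kernel is torsion free \cite[Proposition VII.3.1]{Silverman}.
\end{proof}

\begin{condition}\label{star}
A quadratic form $q_2$ and a cubic form $q_3$ on a vector space satisfy $(*)$ if $q_2\neq0$ and some irreducible factor of $q_2$ does not divide $q_3$.
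\end{condition}

For $q_2\ne0$, condition $(*)$ says that over an algebraic closure there is a vector $v$ with $q_2(v)=0$ and $q_3(v)\neq0$. In particular it is unaffected by field extensions.

\begin{proposition}\label{doublepoint}
Let $B$ be a variety over $k$ with $B(k)$ dense, and put $K=k(B)$. Let $g=q_2+\cdots+q_6\in K[v_1,\ldots,v_m]$ be squarefree, with $q_i$ homogeneous of degree $i$ and $q_6\neq0$. Suppose that $q_2$ and $q_3$ satisfy $(*)$, and that the affine quadric $z^2=q_2(v)$ has a smooth $K$-point. If the function field of a variety $Y$ over $k$ embeds over $k$ into $K(v_1,\ldots,v_m)(\sqrt g)$, then $Y(k)$ is dense in $Y$.
\end{proposition}
\begin{proof}
Let $Q$ be the component of the quadric through the smooth $K$-point. If $q_2$ has rank $1$, then $Q$ is a hyperplane. Otherwise $Q$ is the whole quadric, which is rational by projection from that point. In both cases $F=K(Q)=K(v,z)$ is a finite extension of $K(v)$, and it is the function field of $U=B\times\AA^m$, which has a dense set of $k$-points.

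The map $(t,v)\mapsto tv$ is smooth where $t\neq0$, so $t$ is the only repeated factor of $g(tv)$ in $K[t,v]$. As $q_2$ and $q_6$ are nonzero, the right-hand side of
$$
E\colon\quad y^2=q_2(v)+q_3(v)t+\cdots+q_6(v)t^4
$$
is a separable quartic over $F$. Take an irreducible factor of $q_2$ that does not divide $q_3$, and extend the associated valuation from $K(v)$ to $F$. By Lemma \ref{quartic}, the curve $E$ is birational to an elliptic curve with an $F$-point of infinite order. Since $(ty)^2=g(tv)$, the subfield $K(tv,ty)$ of $F(E)$ is isomorphic to $K(v)(\sqrt g)$. Now apply Lemma \ref{multiples}.
\end{proof}

We return to the sextic $S$. Let $\Phi$ be the symmetric $6$-linear form with $f(x)=\Phi(x,\ldots,x)$; exponents will indicate repeated arguments. For vectors $p$ and $v$ we have
$$
f(p+tv)=\sum_{i=0}^6 q_i(p;v)\,t^i,\qquad q_i(p;v)=\binom6i\Phi(p^{6-i},v^i).
$$
Let $C$ be a smooth, projective, geometrically integral curve over $k$, with a nonconstant morphism $\nu\colon C\to S$. Put $K=k(C)$ and let $p\in K^{n+1}$ represent $\nu$. The cone over the tangent hyperplane at this point is
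$$
T=\{v\in K^{n+1} : q_1(p;v)=0\}.
$$
From now on $q_i$ denotes the restriction of $q_i(p;\cdot)$ to $T$. A prime on a vector denotes its derivative with respect to a nonconstant element of $K$. The equation $f(p)=0$ and its derivative give $p\in T$ and $p'\in T$. For $v\in T$ and a scalar $\lambda$, expanding $f\big((1+\lambda t)p+tv\big)$ shows
\begin{equation}\label{shift}
q_2(v+\lambda p)=q_2(v),\qquad q_3(v+\lambda p)=q_3(v)+4\lambda\, q_2(v).
\end{equation}

\begin{lemma}\label{gauss}
The following statements hold.
\begin{enumerate}
\item The Gauss map $\gamma$, which sends a point of $S$ to its tangent hyperplane, is finite, and every hyperplane section of $S$ is reduced.
\item The vector $p'$ is not in the radical of $q_2$. In particular, $q_2\neq0$.
\item There are only finitely many planar points on $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
The partial derivatives of $f$ have no common zero, so $\gamma$ is a morphism with $\gamma^*\OO(1)=\OO_S(5)$. It is therefore finite. A hyperplane section is a hypersurface of dimension $n-2\geq1$ whose singular points form a fiber of $\gamma$, so it is reduced.

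The map $\gamma\circ\nu$ is represented by the linear form $\Phi(p^5,\cdot)$, whose derivative is $5\Phi(p^4,p',\cdot)$. If $p'$ were in the radical of $q_2$, then this derivative would vanish on $T$ and so be a multiple of $\Phi(p^5,\cdot)$. In characteristic zero that makes $\gamma\circ\nu$ constant, contradicting (1).

The planar points are those where the quadratic term of $f$ vanishes on the tangent hyperplane. They form a closed subset, which by (2), applied over $\kbar$, contains no curve.
\end{proof}

\begin{definition}
The curve $\nu\colon C\to S$ is good if the forms $q_2$ and $q_3$ on $T$ satisfy $(*)$.
\end{definition}

\begin{proposition}\label{explicit}
Let $c\in k^*$. Suppose that $C$ is good, that $C(k)$ is infinite, and that the quadric $z^2=c\,q_2(v)$ in $\AA^1\times T$ has a smooth $K$-point. Then $X_c(k)$ is dense in $X_c$. In particular, if $S$ contains a good line defined over $k$, then $X_c(k)$ is dense for every $c\in k^*$.
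\end{proposition}
\begin{proof}
As $S$ contains no hyperplane, we can choose a complement $V$ of $Kp$ in $T$ on which $f$ is not identically zero. On $V$ consider the polynomial
$$
g(v)=c\,f(p+v)=c\,(q_2+\cdots+q_6)(v).
$$
It has degree $6$, and it is squarefree by Lemma \ref{gauss}(1), applied over $K$. By \eqref{shift}, condition $(*)$ and the existence of a smooth point on the quadric both pass from $T$ to $V$.

Let $W$ be a variety over $k$ with function field $K(V)(\sqrt g)$. The formulas $x=p+v$ and $w=\sqrt g$ define a rational map $W\dashrightarrow X_c$. Since $\gamma\circ\nu$ is not constant, the closure of the image of $W$ in $\PP^n$ contains infinitely many hyperplanes, so it equals $\PP^n$. As $X_c$ is irreducible and finite over $\PP^n$, the map $W\dashrightarrow X_c$ is dominant. Proposition \ref{doublepoint}, with $B=C$, gives the first statement.

For a line, write $p=e_0+se_1$ with $e_0,e_1\in k^{n+1}$ and $K=k(s)$. Then $p'=e_1$, and $q_2(e_1)=0$ because the line lies in $S$. By Lemma \ref{gauss}(2), the point $(z,v)=(0,e_1)$ is smooth on the quadric, whatever the value of $c$.
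\end{proof}

It remains to find good curves. In the next two statements we assume $k=\kbar$.

\begin{lemma}\label{divides}
If $C$ is not good, then $q_3=\mu\, q_2$ for a linear form $\mu$ on $T$, and $\mu(p)=4$.
\end{lemma}
\begin{proof}
The form $q_2$ is nonzero, and each of its irreducible factors divides $q_3$. If $q_2$ has rank at least $2$, then it is squarefree, so it divides $q_3$.

Suppose $q_2$ has rank $1$, and let $R$ be its radical. Then $q_3$ vanishes on $R$, and Lemma \ref{gauss}(2) gives $T=R\oplus Kp'$. Take $v\in R$. Differentiating $\Phi(p^5,v)=0$ gives
$$
\Phi(p^5,v')=-5\,\Phi(p^4,p',v)=0,
$$
so $v'\in T$. Differentiating $\Phi(p^4,v^2)=0$ then gives
$$
4\,\Phi(p^3,p',v^2)=-2\,\Phi(p^4,v,v')=0.
$$
Thus $q_3(v+\lambda p')$ has no terms of degree $0$ or $1$ in $\lambda$. Since $q_2(v+\lambda p')=\lambda^2q_2(p')$, again $q_2$ divides $q_3$. The equality $\mu(p)=4$ follows from \eqref{shift}.
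\end{proof}

\begin{proposition}\label{residue}
If $C$ is not good, then $\nu(C)$ contains a planar point. A line on $S$ that is not good contains at least two planar points.
\end{proposition}
\begin{proof}
Let $\mu$ be as in Lemma \ref{divides}, and consider the rational differential $\omega=\mu(dp)$ on $C$. Fix a point $P\in C$, with local ring $\OO$ and uniformizer $u$. Write $p=u^{m_P}p_0$, where $p_0\in\OO^{n+1}$ is nonzero modulo $u$. Replacing $p$ by $p_0$ replaces $\mu$ by $\mu_0=u^{m_P}\mu$, and $\mu_0(p_0)=4$. Hence
\begin{equation}\label{local}
\omega=4m_P\,\frac{du}{u}+\mu_0\Big(\frac{dp_0}{du}\Big)\,du .
\end{equation}
Because $S$ is smooth, the linear form $q_1(p_0;\cdot)$ is nonzero modulo $u$. Its kernel $\Lambda=T\cap\OO^{n+1}$ is therefore a free module that reduces to the cone over the tangent hyperplane at $\nu(P)$. The forms $q_2(p_0;\cdot)$ and $q_3(p_0;\cdot)$ on $\Lambda$ have coefficients in $\OO$.

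Suppose $\nu(P)$ is not planar. Then $q_2(p_0;\cdot)$ is nonzero on $\Lambda/u\Lambda$, so by Gauss's lemma the quotient $\mu_0$ has coefficients in $\OO$. As $dp_0/du\in\Lambda$, the last term of \eqref{local} is regular at $P$, and $\omega$ has residue $4m_P$ there. If $\nu(C)$ had no planar points, the sum of the residues of $\omega$ would be
$$
4\sum_{P\in C} m_P=-4\deg\nu^*\OO(1)\neq0,
$$
contradicting the residue theorem. This proves the first statement.

Now let $C$ be a line. The partial derivatives of $f$ have no common zero on $C$, so there are $v_1,v_2\in k^{n+1}$ for which the quintic forms $q_1(\cdot\,;v_1)$ and $q_1(\cdot\,;v_2)$ have no common zero on $C$. They define a map $C\to\PP^1$ of degree $5$. Its ramification divisor has degree $8$, and each point contributes at most $4$, so there are at least two ramification points. Parametrize $C$ by $p=e_0+se_1$ in such a way that $s=\infty$ is unramified.

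For a vector $v$, put $A_v(x)=q_1(e_0+xe_1;v)$, and let a dot denote differentiation with respect to the new variable $x$. Since $f$ vanishes on $C$, we have
$$
f\big(p+t(v+\xi e_1)\big)=\sum_{i\geq1}q_i\big(e_0+(s+t\xi)e_1;v\big)\,t^i.
$$
For $v\in T$ it follows that
$$
q_2(v+\xi e_1)=\dot A_v(s)\,\xi+q_2(v),\qquad
q_3(v+\xi e_1)=\tfrac12\ddot A_v(s)\,\xi^2+(\text{terms of lower degree in }\xi).
$$
Comparing coefficients of $\xi^2$ in $q_3=\mu q_2$ yields $\ddot A_v(s)=2\mu(e_1)\dot A_v(s)$. We apply this to the vector $v=A_{v_1}(s)v_2-A_{v_2}(s)v_1$, which lies in $T$. In terms of the Wronskian $D=A_{v_1}\dot A_{v_2}-A_{v_2}\dot A_{v_1}\neq0$, we have $\dot A_v(s)=D(s)$ and $\ddot A_v(s)=\dot D(s)$. Therefore
$$
\omega=\mu(e_1)\,ds=\frac{\dot D(s)}{2D(s)}\,ds .
$$
The ramification points are zeros of $D$, so they are poles of $\omega$. At these points $m_P=0$, so by the discussion of \eqref{local} they are planar.
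\end{proof}

\begin{proof}[Proof of Theorem \ref{maintwo}]
A line as in (1) is good by Proposition \ref{residue}, so (1) follows from Proposition \ref{explicit}.

For (2), we first work over $\kbar$. The normalization $C$ of the given curve is good by Proposition \ref{residue}. If $q_2$ has rank at least $2$, then $z^2-q_2(v)$ has a nondegenerate ternary subform. By Tsen's theorem this subform has a nontrivial zero over $K=\kbar(C)$, which is a smooth point of the quadric.

Otherwise $q_2=a\ell^2$ for some $a\in K^*$ and a linear form $\ell$. Take $P\in C$ and use the notation of the previous proof. We have $q_2=u^{4m_P}q_2(p_0;\cdot)$, and $q_2(p_0;\cdot)$ is nonzero on $\Lambda/u\Lambda$ because $\nu(P)$ is not planar. By Gauss's lemma, $a$ has even order at $P$. Thus $K(\sqrt a)$ is unramified over $K$, so it also has genus at most $1$. We replace $C$ by the curve with this function field. It is still good, and the quadric is now a union of two distinct hyperplanes defined over $K$, so it has a smooth $K$-point.

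In both cases the curve, the map $\nu$, and the smooth point are defined over a finite extension of $k$. Over a further finite extension, $C$ has infinitely many points; for genus $1$ see \cite[Theorem 10.1]{FJ}. Proposition \ref{explicit} then applies with $c=1$.
\end{proof}

\begin{remark}
A line with two planar points may or may not be good. For $f=x_0^5x_2+x_1^5x_3+x_2^6+x_3^6$ and $p=(1,s,0,0)$, the vector $(0,\xi,-s^5z,z)$ gives $q_2=5s^4\xi z$ and $q_3=10s^3\xi^2z$, so this line is not good. For $f=x_0^6-x_1^6+x_2^6-x_3^6$ and $p=(1,1,s,s)$, the vector $(-s^5z,\,s^5z,\,\xi+z,\,\xi-z)$ gives
$$
q_2=60s^4\xi z,\qquad q_3=120s^3\xi^2z+40(s^3-s^{15})z^3,
$$
so this line is good. By Proposition \ref{explicit}, the solutions over $\QQ$ of $w^2=c(x_0^6-x_1^6+x_2^6-x_3^6)$ are Zariski dense for every $c\in\QQ^*$.
\end{remark}

\begin{lemma}\label{lines}
Suppose $n\geq5$, and let $\mathcal{L}$ be a finite set of lines in $\PP^n_\kbar$. Then $S$ contains a line outside $\mathcal{L}$ that is defined over an extension of $k$ of degree at most $60480$.
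\end{lemma}
\begin{proof}
Let $f_0$ be the restriction of $f$ to a linear subspace $\PP^5$ defined over $k$; it need not be nonsingular. Let $G$ be the Grassmannian of lines in $\PP^5$, which has dimension $8$, and let $\mathcal{U}$ be its tautological subbundle. The lines on a sextic form the zero scheme of a section of the bundle $\mathrm{Sym}^6\,\mathcal{U}^*$ of rank $7$. With $e=c_1(\mathcal{U}^*)$ and $d=c_2(\mathcal{U}^*)$, the splitting principle gives
$$
c_7(\mathrm{Sym}^6\,\mathcal{U}^*)=432\,de\,(5e^2+16d)(2e^2+d)=432\,de\,(10e^4+37de^2+16d^2).
$$
On $G$ we have $de^6=5$, $d^2e^4=2$, and $d^3e^2=1$, so this class has Pl\"ucker degree $432\cdot140=60480$.

The variety of pairs consisting of a sextic and a line on it has dimension one more than the space of sextics. Hence there is a sextic $f_1$ over $k$ whose scheme of lines has dimension at most $1$. By semicontinuity the same holds for $f_0+\lambda(f_1-f_0)$ over $k(\lambda)$, so the scheme of lines of this sextic is a curve of degree $60480$. Its scheme-theoretic closure in $G\times\AA^1$ is flat over $\AA^1$. The fiber at $\lambda=0$ therefore has dimension $1$ and degree $60480$, and its points are lines on $S$.

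Let $\Gamma$ be a one-dimensional irreducible component of this fiber, with its reduced structure. As $k$ is infinite, there is a hyperplane over $k$ in Pl\"ucker space that does not contain $\Gamma$ and avoids $\mathcal{L}$. It meets $\Gamma$ in a nonempty finite scheme of degree at most $60480$, and any closed point of that scheme gives the required line.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainone}]
By Lemma \ref{gauss}(3), only finitely many lines contain two planar points. Lemma \ref{lines} gives a line on $S$ with at most one planar point, defined over an extension $k'$ of degree at most $60480$. Now apply Theorem \ref{maintwo}(1) over $L$.
\end{proof}

For Corollary \ref{fano} we also need the del Pezzo varieties of degree one. Following the treatment of threefolds in \cite{BT}, we use a singular double section.

\begin{lemma}\label{degreeone}
Suppose $n\geq5$. Let $Y\subset\PP(1^n,2,3)$ be a smooth variety given by $y^2=x^3+a(u)x+b(u)$, where $a$ and $b$ are forms of degrees $4$ and $6$ in $u_1,\ldots,u_n$. Then rational points are potentially dense on $Y$.
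\end{lemma}
\begin{proof}
The cubic $h=x^3+ax+b$ is irreducible over $\kbar(u)$. Indeed, a root would be a quadratic form $\rho$, and $Y$ would be singular where $y=x-\rho=3\rho^2+a=0$. Now set $u_n=1$. The roots of $h$ are not polynomials, so their third derivatives do not all vanish identically. After a finite extension of $k$ and a translation of $\AA^{n-1}$, we may therefore assume that $h$ has distinct roots at $u=0$, and that it has a power series root $\rho=\rho_0+\rho_1+\cdots$ with cubic term $\rho_3\neq0$.

For a quadratic form $q$ on $\AA^{n-1}$, let $g(u)$ be the result of substituting $x=\rho_0+\rho_1+q$ in $h$. It is the product of $(q-\rho_2)-\rho_3-\cdots$ with an invertible power series. Choose $q$ general. Then $g$ has degree $6$, has no terms of degree less than $2$, and its quadratic and cubic terms satisfy $(*)$. By Bertini's theorem on the smooth variety $h=0$, the hypersurface $g=0$ is smooth away from $u=0$, so $g$ is squarefree. After a further finite extension, Proposition \ref{doublepoint}, with $B$ a point, shows that the $k$-points are dense on the variety $U$ given by $y^2=g(u)$.

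The pullback to $U$ of the elliptic fibration of $Y$ has the section $(\rho_0+\rho_1+q,\,y)$. Above $u=0$ the fiber is smooth and the section has order $2$, whereas on the generic fiber it does not have order $2$. In characteristic zero a torsion section has the same order on all smooth fibers, so this section has infinite order. Lemma \ref{multiples} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fano}]
Potential density depends only on the variety over $\kbar$, and it follows from unirationality over $\kbar$. We go through the classification. For index at least $n-1$ it is due to Kobayashi--Ochiai and Fujita; see \cite[Chapter 3]{IP}. For index $n-2$ it is due to Mukai \cite{Mukai} and Mella \cite{Mella}, together with Wi\'sniewski \cite{Wone,Wtwo}.

The varieties of Picard number at least $2$ are $\PP^3\times\PP^3$, the product of $\PP^2$ with a quadric threefold, and two projective bundles over $\PP^3$. These are rational. So are projective spaces, quadrics, intersections of two quadrics, linear sections of $\mathrm{Gr}(2,5)$, Gushel--Mukai varieties of dimension at least $5$ \cite{DK}, and the Mukai varieties of genus $7$ to $10$ \cite{KP}. Cubics and intersections of a quadric and a cubic are unirational \cite[\S10.1]{IP}. On smooth quartics of dimension at least $3$ rational points are potentially dense by \cite{HT}.

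An intersection of three quadrics in $\PP^{n+3}$ with $n\geq5$ contains a plane \cite[Th\'eor\`eme 2.1]{DM}. Its equations then have the form $M(v)x+b(v)=0$, where $x$ has three coordinates, $v$ has $n+1$, and $M$ is a $3\times3$ matrix of linear forms. The projectivized normal bundle of the plane is given by $M(v)x=0$ in $\PP^2\times\PP^n$. It has dimension $n-1$, so it does not dominate $\PP^n$, and $\det M\neq0$. Solving for $x$ shows that the variety is rational.

Next let $Y\to Z$ be a double cover branched along a quartic section, where $Z$ is $\PP^n$ or a quadric. The preimage $\Sigma$ of a general plane in $Z$ is a del Pezzo surface of degree $2$. The pairs consisting of a point $P\in\Sigma$ and a plane $\Pi\subset Z$ through its image form a rational variety, and these planes cover $Z$. For the generic pair, the preimage of $\Pi$ is a del Pezzo surface of degree $2$ on which $P$ is a rational point outside the ramification curve and the exceptional curves. That surface is unirational over its field of definition \cite[Corollary 3.3]{STVA}, so $Y$ is unirational.

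The only remaining varieties are the sextics in $\PP(1^n,2,3)$, covered by Lemma \ref{degreeone}, and the sextic double covers of $\PP^n$, covered by Theorem \ref{mainone}.
\end{proof}

\end{document}
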